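\documentclass[11pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\fx}{\F\langle X\rangle}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Pc}{\mathbb{P}_c}
\newcommand{\PB}[1]{\mathbb{P}_{#1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rank}{\mathop{\mathrm{rank}}}
\newcommand{\sgn}{\mathop{\mathrm{sgn}}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\cost}{\mathrm{cost}}

\title{Proof Lower Bounds, Help Polynomials, and Matrix Identities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

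\begin{abstract}
  We study equational proofs of polynomial identities in which every
  line may contain arbitrary arithmetic circuits. We treat the axioms
  used in a proof as algebraic branching programs with help
  polynomials, and bound their number by the rank of a communication
  matrix. For every $d\geq 3$ and every finite basis of the identities
  of $d\times d$ matrices, we give explicit identities that have
  noncommutative circuits of size $O(n)$ and need proofs with
  $\Omega(2^n)$ lines. This proves a conjecture of Li and Tzameret,
  with an exponential bound in place of a polynomial one. It also
  separates the proof systems for $d-1$ and $d$ exponentially. For the
  commutative arithmetic proofs of Hrube\v{s} and Tzameret, we give
  explicit identities of size $s$ that need $\Omega(s^{1.68})$ lines.
\end{abstract}

\section{Introduction}

Proof complexity looks for true statements that are short to write
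down but long to prove. For several weak proof systems the search has
succeeded. Exponential lower bounds are known, for instance, for
resolution \cite{Ha} and for bounded-depth Frege proofs \cite{PBI}. In
these systems each line of a proof is a simple object, and the lower
bounds depend on that simplicity.

Much less is known when the lines may be arbitrary circuits. A basic
example is the system $\Pc$ of \emph{arithmetic proofs}, due to
Hrube\v{s} and Tzameret \cite{HT09,HT15}. It derives equations between
arithmetic circuits from the axioms of a commutative ring. It is an
algebraic counterpart of Extended Frege, and it has polynomial-size
proofs of the basic determinant identities \cite{HT15}. To our
knowledge, no superlinear lower bound on the number of lines of such
proofs was known.

Hrube\v{s} \cite{Hr} proposed to count the uses of a single axiom, the
commutative law. He showed that some identities in $n$ variables need
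$\Omega(n^2)$ uses. Li and Tzameret \cite{LT} extended this approach to
a hierarchy of proof systems. At level $d$ the commutative law is
replaced by a finite basis of the identities of the matrix algebra
$\Mat_d(\F)$, so level $1$ is $\Pc$. For $d\geq 3$, in characteristic
zero, they showed that some identities in $n$ variables need
$\Omega(n^{2d})$ instances of the basis. Both results are proved by
counting and do not provide hard identities with small circuits. They
therefore do not show that a proof must be longer than the statement it
proves. Li and Tzameret conjectured that there are hard identities
whose circuits are polynomially smaller than the number of instances
they need.

This paper addresses the following two problems.

\begin{enumerate}
\item Proving lower bounds for proofs of matrix identities. We want
  explicit identities of $\Mat_d(\F)$ with small noncommutative
  circuits that need many lines at level $d$ of the hierarchy,
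  whichever finite basis is used.

\item Proving lower bounds for $\Pc$. We want explicit identities that
  need a number of lines superlinear in their circuit size.
\end{enumerate}

Here a family of identities is \emph{explicit} if its $n$th member, as
an equation between circuits, can be printed in time polynomial in $n$.

Our method comes from the work of Arvind and Srinivasan \cite{AS} on
noncommutative algebraic branching programs (ABPs) whose edges may
carry arbitrary \emph{help polynomials}. Extending Nisan's argument
\cite{N}, they write the communication matrix of such a program as a
matrix of low rank plus terms from the help polynomials that cross the
cut. A lower bound follows for any polynomial whose matrix is remote,
in the rank metric, from the span of the crossing terms. An axiom in a
proof is a fixed small program into which the prover substitutes
arbitrary polynomials, so it is an ABP with help polynomials. We choose
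the communication matrix so that the crossing terms of every axiom
cancel, no matter what is substituted.

\subsection*{Contributions of this paper}

\begin{enumerate}
\item For every $d\geq 3$ we give explicit identities of $\Mat_d(\F)$
  with $n+2$ variables, degree $O(n)$ and circuit size $O(n)$ whose
  proofs at level $d$ need $\Omega(2^n)$ lines
  (Theorem~\ref{thm_exp}). For every constant $\ell$ we also give
  identities of constant degree and circuit size $O(n)$ that need
  $\Omega(n^\ell)$ lines (Theorem~\ref{thm_const}). These results
  prove the conjecture of Li and Tzameret, and they hold for every
  choice of basis.

\item The same identities have proofs with $O(1)$ lines at level
  $d-1$. Thus, from level $2$ on, each level of the hierarchy is
  exponentially stronger than the next (Theorem~\ref{thm_hier}).

\item In $\Pc$, the associativity of $m\times m$ matrix multiplication
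  needs $m^4/16$ lines. With fast matrix multiplication this gives
  identities of size $s$ that need $\Omega(s^{1.68})$ lines
  (Theorem~\ref{thm_pc} and Corollary~\ref{cor_pc}). We do not obtain
  superpolynomial bounds for levels $1$ and $2$.
\end{enumerate}

\section{Arithmetic Proofs and the Associative Law}
\label{sec_pc}

In this section we define arithmetic proofs and prove the lower bound
for $\Pc$. The argument is a simple instance of the plan followed in
the rest of the paper.

A \emph{circuit} over a field $\F$ is a directed acyclic graph with one
output. Its leaves are labeled by variables or field elements, and its
other nodes are sum or product gates with two ordered inputs. Its
\emph{size} is its number of nodes. A \emph{proof} is a sequence of
equations between circuits, called \emph{lines}. Each line is an axiom
or follows from earlier lines by one of the rules
\[
\frac{F=G}{G=F},\qquad
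\frac{F=G\quad G=H}{F=H},\qquad
\frac{F_1=G_1\quad F_2=G_2}{F_1+F_2=G_1+G_2},\qquad
\frac{F_1=G_1\quad F_2=G_2}{F_1\cdot F_2=G_1\cdot G_2}.
\]
The axioms of $\Pc$ \cite{HT15} are the following, for arbitrary
circuits:
\begin{itemize}
\item $F=F$, and the true equations $a=b+c$ and $a=b\cdot c$ between
  field elements;
\item the commutative and associative laws for $+$ and $\cdot$, the
  distributive law, and the laws $F+0=F$, $F\cdot 0=0$ and
  $F\cdot 1=F$;
\item the circuit axioms, which say that a sum or product of two
  circuits that share nodes equals the sum or product of disjoint
  copies of them.
\end{itemize}

We will count only the uses of the law
$(F\cdot G)\cdot H=F\cdot(G\cdot H)$. Let $\cN$ be the free
commutative, nonassociative $\F$-algebra with unit on our variables. It
has a basis consisting of $1$ and the unordered binary trees whose
leaves are labeled by variables. The product of two trees joins them
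under a new root. Every circuit $F$ computes an element
$\hat F\in\cN$. (Nonassociative circuits were studied in \cite{HWY}.)
For $g_1,g_2,g_3\in\cN$, the \emph{associator} is
\[
[g_1,g_2,g_3]=(g_1g_2)g_3-g_1(g_2g_3).
\]
It is trilinear, and it vanishes if some $g_i$ is a scalar.

\begin{lemma}\label{lem_assoc_ideal}
  If $F=G$ has a $\Pc$-proof that uses the associative law for products
  $q$ times, then $\hat F-\hat G$ lies in an ideal of $\cN$ generated
  by at most $q$ associators.
\end{lemma}
\begin{proof}
  Each use of the law gives an associator. Let $J$ be the ideal that
  these generate. All the other axioms hold in $\cN$, so every axiom in
  the proof holds in $\cN/J$. The four rules preserve equality in
  $\cN/J$.
\end{proof}

Let $A,B,C,D$ be $m\times m$ matrices of distinct variables. A circuit
for matrix multiplication is \emph{bilinear} if it multiplies linear
forms in the entries of the first matrix by linear forms in the entries
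of the second, and outputs linear combinations of these products. By
bilinearity, such a circuit computes the usual sums of products when
its inputs come from any $\F$-algebra, associative or not. Using any
bilinear circuit for the four matrix products, form the equation
\begin{equation}\label{eq_assoc}
\sum_{i,l}\big((AB)C\big)_{il}\cdot D_{li}
\;=\;\sum_{i,l}\big(A(BC)\big)_{il}\cdot D_{li}.
\end{equation}

\begin{theorem}\label{thm_pc}
  Over any field, every $\Pc$-proof of Equation~(\ref{eq_assoc}) uses
  the associative law for products at least $m^4/16$ times.
\end{theorem}
\begin{proof}
  The \emph{type} of a variable is the matrix that it belongs to. Call
  a tree \emph{marked} if it has exactly four leaves, one of each of
  the types $A,B,C,D$, and two sibling leaves have types $\{A,B\}$ or
  $\{C,D\}$.

  We define a linear map $K$ from $\cN$ to $m^4\times m^4$ matrices.
  The rows are indexed by pairs of variables of types $(A,C)$, and the
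  columns by pairs of types $(B,D)$. A marked tree with leaves
  $a,b,c,e$, of types $A,B,C,D$ respectively, is sent to the matrix
  with a single $1$ in row $(a,c)$ and column $(b,e)$. All other basis
  elements are sent to $0$.

  In $\cN$, the difference of the two sides of
  Equation~(\ref{eq_assoc}) is
  \[
  w_0=\sum_{i,j,k,l}\big((A_{ij}B_{jk})C_{kl}\big)D_{li}
  -\sum_{i,j,k,l}\big(A_{ij}(B_{jk}C_{kl})\big)D_{li}.
  \]
  The trees in the first sum are marked and those in the second are
  not. Hence $K(w_0)$ is a permutation matrix, of rank $m^4$. By
  Lemma~\ref{lem_assoc_ideal} and the subadditivity of rank, it is
  enough to prove the following claim.

  \begin{claim}
    If $w$ lies in the ideal generated by a single associator
    $t=[g_1,g_2,g_3]$, then $\rank K(w)\leq 16$.
  \end{claim}

  We first show that $K(t)=0$. By trilinearity we may assume that
  $g_1,g_2,g_3$ are trees which together have one leaf of each type and
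  no other leaves. Then one $g_i$ consists of two sibling leaves $p,p'$,
  and the other two are single leaves. The leaves $p,p'$ are siblings
  in both $(g_1g_2)g_3$ and $g_1(g_2g_3)$. The only other pair of leaves
  that can be siblings is the complementary pair, and the sets
  $\{A,B\}$ and $\{C,D\}$ are complementary. So each of the two trees
  is marked if and only if $p,p'$ have types $\{A,B\}$ or $\{C,D\}$.
  The two trees have the same leaves, and their images cancel.

  Now $w$ is a linear combination of products
  $(\cdots((t\mu_1)\mu_2)\cdots)\mu_r$, where $r\geq 0$ and the $\mu_i$
  are trees. Every tree occurring in $t$ has at least three leaves. So
  only the products with $r=0$, or with $r=1$ and $\mu_1$ a variable,
  can contain marked trees. As $K(t)=0$, there is a linear form $g_4$
  such that
  \[
  K(w)=K\big(((g_1g_2)g_3)g_4\big)-K\big((g_1(g_2g_3))g_4\big).
  \]
  Only the linear parts of $g_1,g_2,g_3$ contribute to $K(tg_4)$, so we
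  may assume that these are linear forms too. Split each $g_i$ into its
  parts of the four types. In each of the two products, exactly $8$
  ways of assigning types to $g_1,\ldots,g_4$ give marked trees. Each
  of them contributes an outer product of two vectors. This proves the
  claim and the theorem.
\end{proof}

\begin{corollary}\label{cor_pc}
  Over any field, there are explicit identities of circuit size $s$
  whose $\Pc$-proofs need $\Omega(s^{1.68})$ lines.
\end{corollary}
\begin{proof}
  Over every field, $m\times m$ matrices can be multiplied by bilinear
  circuits of size $O(m^{2.376})$ \cite{CW}; see
  \cite[Chapter 15]{BCS}. These circuits come from the recursive use of
  one fixed algorithm, so they are explicit. Finally,
  $4/2.376>1.68$.
\end{proof}

\begin{remark}
  In general the exponent is any number below $4/\omega$, where
  $\omega$ is the exponent of matrix multiplication. The connection
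  between the number of axiom instances and the rank of a coefficient
  tensor appears in \cite{Hr,LT}. What Equation~(\ref{eq_assoc}) adds
  is that the pairing $(A,C)\,|\,(B,D)$, which has large rank, is used
  by neither of its two circuits.
\end{remark}

\section{Matrix Identities and ABPs with Help Polynomials}
\label{sec_mat}

Let $\fx$ be the ring of polynomials over $\F$ in a set $X$ of
noncommuting variables. A polynomial is an \emph{identity of
  $\Mat_d(\F)$} if it vanishes whenever $d\times d$ matrices over $\F$
are substituted for its variables. An \emph{instance} of
$P(u_1,\ldots,u_r)$ is a polynomial $P(g_1,\ldots,g_r)$ with
$g_1,\ldots,g_r\in\fx$. A set $\cB$ of identities of $\Mat_d(\F)$ is a
\emph{basis} if the instances of its members generate the two-sided
ideal of all identities. In characteristic zero a finite basis exists
for every $d$, by Kemer's theorem \cite{K}.

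\begin{definition}[\cite{LT}]
  Let $\cB$ be a finite set of identities of $\Mat_d(\F)$, each given
  by a fixed formula. The proof system $\PB{\cB}$ is obtained from
  $\Pc$ as follows. The commutative law for products is kept only when
  one factor is a field element, and the distributive law is included
  on both sides. For every $P\in\cB$ and all circuits $G_1,\ldots,G_r$,
  the equation $P(G_1,\ldots,G_r)=0$ is added as an axiom. We call
  these the \emph{$\cB$-axioms}.
\end{definition}

The axioms other than the $\cB$-axioms prove exactly the equations that
hold in $\fx$. So if $\cB$ is a basis, then $\PB{\cB}$ proves $F=0$ if
and only if $F$ computes an identity of $\Mat_d(\F)$. This is level $d$
of the hierarchy.

We use the branching programs of \cite{AS}, with two small changes: the
graph need not be layered, and edge labels may have constant terms.

\begin{definition}
  An \emph{ABP with help polynomials} $g_1,\ldots,g_r\in\fx$ is a
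  directed acyclic graph with a source and a sink, in which each edge
  is labeled by an affine form in new variables $u_1,\ldots,u_r$. Its
  \emph{skeleton} $P(u_1,\ldots,u_r)$ is the sum, over all paths from
  source to sink, of the ordered product of the labels on the path. The
  ABP \emph{computes} $P(g_1,\ldots,g_r)$, and its \emph{size} is its
  number of vertices. It is \emph{$d$-null} if its skeleton is an
  identity of $\Mat_d(\F)$.
\end{definition}

The help polynomials are not restricted in number, degree or
complexity.

\begin{definition}
  For an identity $f$ of $\Mat_d(\F)$, let $\cost_d(f)$ be the least
  total size of a collection of $d$-null ABPs with help polynomials
  such that $f$ lies in the two-sided ideal generated by the
  polynomials they compute.
\end{definition}

This measure does not refer to a basis. For a finite set $\cB$, let
$c_\cB$ be a constant such that every member of $\cB$ is the skeleton
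of an ABP of size at most $c_\cB$. The next lemma is the observation
underlying \cite{Hr,LT}, restated in these terms.

\begin{lemma}\label{lem_lines}
  Let $\cB$ be a finite set of identities of $\Mat_d(\F)$, and let the
  circuit $F$ compute an identity $f$ of $\Mat_d(\F)$. Every
  $\PB{\cB}$-proof of $F=0$ contains at least $\cost_d(f)/c_\cB$ lines
  that are $\cB$-axioms.
\end{lemma}
\begin{proof}
  Suppose the proof has $q$ such lines, whose left sides compute
  $h_1,\ldots,h_q$. Let $J$ be the two-sided ideal generated by the
  $h_i$. Every axiom in the proof holds in $\fx/J$, and the rules
  preserve equality in $\fx/J$. Hence $f\in J$. Each $h_i$ is computed
  by a $d$-null ABP of size at most $c_\cB$, whose help polynomials are
  the polynomials substituted into the axiom. So
  $\cost_d(f)\leq q\,c_\cB$.
\end{proof}

\section{Communication Matrices of Triangular Assignments}
\label{sec_decomp}

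{From} now on $d\geq 3$. We will evaluate polynomials at upper
triangular matrices of order $d+1$, with rows and columns indexed by
$0,1,\ldots,d$. One may think of such an assignment as a weighted
automaton with $d+1$ states, as in \cite{AMS}. State $2$ will play the
role of the cut. We write $G[i,j]$ for an entry of a matrix $G$.

\begin{definition}\label{def_split}
  A \emph{split family} is a family of $\F$-algebra homomorphisms
  $\rho_{\alpha,\beta}$ from $\fx$ to the upper triangular matrices of
  order $d+1$ over $\F$, with $\alpha$ and $\beta$ each ranging over a
  finite set, such that for every variable $x$:
  \begin{itemize}
  \item[(a)] the entries $\rho_{\alpha,\beta}(x)[i,j]$ with
    $i,j\leq 2$ depend only on $\alpha$;
  \item[(b)] the entries $\rho_{\alpha,\beta}(x)[i,j]$ with
    $i,j\geq 2$ depend only on $\beta$;
  \item[(c)] the entry $\rho_{\alpha,\beta}(x)[0,0]$ depends on
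    neither.
  \end{itemize}
  The \emph{communication matrix} of $f\in\fx$ has entries
  \[
  M(f)(\alpha,\beta)=\rho_{\alpha,\beta}(f)[0,d].
  \]
\end{definition}

Restricting an upper triangular matrix to an interval of indices is an
algebra homomorphism. Therefore (a), (b) and (c) hold for every
polynomial $g$ in place of $x$. The entries
$\rho_{\alpha,\beta}(g)[i,j]$ with $i<2<j$, which cross the cut, can
depend on $\alpha$ and $\beta$ jointly.

Fix a split family. For a matrix $G$ of order $d+1$, let $G^-$ be the
$d\times d$ matrix obtained by deleting row $2$ and column $2$. The
remaining rows and columns keep their indices. The following theorem is
our analogue of the decomposition in \cite{AS}.

\begin{theorem}\label{thm_decomp}
  Let $h$ be computed by an ABP of size $S$ with skeleton $P$ and help
  polynomials $g_1,\ldots,g_r$. Then $M(h)=M'+M''$, where
  $\rank M'\leq S$ and
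  \[
  M''(\alpha,\beta)=
  P\big(\rho_{\alpha,\beta}(g_1)^-,\ldots,
  \rho_{\alpha,\beta}(g_r)^-\big)[0,d].
  \]
  In particular, if the ABP is $d$-null then $\rank M(h)\leq S$.
\end{theorem}
\begin{proof}
  Fix $\alpha,\beta$ and put $G_j=\rho_{\alpha,\beta}(g_j)$. For an
  edge $e$, let $L_e$ be the value of its label at $G_1,\ldots,G_r$,
  where a constant $c$ is read as $cI$. Each $L_e$ is upper triangular,
  and it satisfies (a) and (b). Expanding the matrix products gives
  \begin{equation}\label{eq_walks}
  M(h)(\alpha,\beta)=\sum_{(e_1,\ldots,e_l)}\ \
  \sum_{0=i_0\leq i_1\leq\cdots\leq i_l=d}\ \
  \prod_{k=1}^{l}L_{e_k}[i_{k-1},i_k],
  \end{equation}
  where the outer sum is over the paths from source to sink. Let $M'$
  collect the terms in which some $i_k$ equals $2$, and let $M''$
  collect the others.

  The terms of $M''$ are exactly those in the expansion of
  $\sum (L_{e_1}^-\cdots L_{e_l}^-)[0,d]$. The map $G\mapsto G^-$ is
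  linear and sends the identity matrix to the identity matrix. So
  $L_e^-$ is the value of the label of $e$ at $G_1^-,\ldots,G_r^-$.
  This gives the stated formula for $M''$.

  For a term of $M'$, let $k\geq 1$ be the least index with $i_k=2$,
  and let $v$ be the head of $e_k$. Grouping the terms by $v$, we get
  \[
  M'(\alpha,\beta)=\sum_v a_v\,b_v.
  \]
  Here $a_v$ is the sum of the products in Equation~(\ref{eq_walks})
  taken over paths from the source to $v$ and sequences
  $0=i_0\leq\cdots\leq i_{k-1}<i_k=2$. Likewise $b_v$ is the sum over
  paths from $v$ to the sink and nondecreasing sequences from $2$ to
  $d$. By (a), $a_v$ depends only on $\alpha$. By (b), $b_v$ depends
  only on $\beta$. Hence $M'$ is a sum of $S$ matrices of rank at most
  one.

  Finally, the $G_j^-$ are $d\times d$ matrices over $\F$. So $M''=0$
  if $P$ is an identity of $\Mat_d(\F)$.
\end{proof}

An axiom may be multiplied on both sides by many different polynomials
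in the course of a proof. We now show that this does not increase the
rank.

\begin{theorem}\label{thm_rank}
  For every identity $f$ of $\Mat_d(\F)$ and every split family,
  \[
  \rank M(f)\leq \cost_d(f).
  \]
\end{theorem}
\begin{proof}
  Let $h$ be computed by a $d$-null ABP of size $S$. By the
  subadditivity of rank, it suffices to show that $\rank M(w)\leq S$
  for every $w=\sum_k p_k\,h\,q_k$ with $p_k,q_k\in\fx$.

  Write $\rho=\rho_{\alpha,\beta}$. The restrictions of $\rho$ to the
  intervals $\{0,\ldots,d-1\}$ and $\{1,\ldots,d\}$ are homomorphisms
  to $\Mat_d(\F)$. Both vanish on $h$, which is an identity. So every
  entry of $\rho(h)$ other than $\rho(h)[0,d]$ is zero, and
  \[
  M(w)(\alpha,\beta)=M(h)(\alpha,\beta)\cdot
  \sum_k \rho(p_k)[0,0]\;\rho(q_k)[d,d].
  \]
  By (b) and (c), the last sum depends only on $\beta$. Thus $M(w)$ is
  obtained from $M(h)$ by scaling its columns, and
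  Theorem~\ref{thm_decomp} gives $\rank M(w)\leq S$.
\end{proof}

\begin{remark}
  In \cite{AS} the help polynomials are given first. Their crossing
  terms span a subspace, and a remote point for that subspace is
  computed afterwards. In a proof, the help polynomials are chosen
  after the identity, so one point must be remote for all choices. For
  arbitrary skeletons this is impossible, since $f$ can be its own help
  polynomial. It becomes possible for $d$-null skeletons because the
  walks that jump over the cut use only $d$ states.
\end{remark}

\section{Remote identities for the rank metric}
\label{sec_remote}

We now need identities whose communication matrices have large rank.
For polynomials $p_0,\ldots,p_e$ and $q_1,\ldots,q_e$, put
\[
\Alt(p_0,\ldots,p_e;\,q_1,\ldots,q_e)=
\sum_{\sigma}\sgn(\sigma)\,
p_{\sigma(0)}\,q_1\,p_{\sigma(1)}\,q_2\cdots q_e\,p_{\sigma(e)},
\]
where $\sigma$ ranges over the permutations of $\{0,\ldots,e\}$. The
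following fact is classical; see \cite{Fo}.

\begin{lemma}\label{lem_alt}
  If $p_0,\ldots,p_e$ are powers of one variable $z$, then for all
  $q_1,\ldots,q_e$ the polynomial
  $\Alt(p_0,\ldots,p_e;q_1,\ldots,q_e)$ is an identity of
  $\Mat_e(\F)$.
\end{lemma}
\begin{proof}
  Substitute $e\times e$ matrices for the variables. With the values of
  the $q_i$ fixed, $\Alt$ is an alternating multilinear function of its
  first $e+1$ arguments. By the Cayley--Hamilton theorem, the powers of
  an $e\times e$ matrix span a space of dimension at most $e$. So these
  arguments are linearly dependent, and the value is zero.
\end{proof}

Let $X$ contain the variables $z,y,x_1,\ldots,x_n$. For
$S\subseteq[n]$, let $x_S$ be the product of the $x_i$ with $i\in S$ in
decreasing order of $i$, and let $\bar x_S$ be the product in
increasing order. Both are $1$ if $S$ is empty. For a family $\cS$ of
subsets of $[n]$, define
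\begin{equation}\label{eq_f}
f_\cS=\sum_{S\in\cS}
\Alt\big(1,z,\ldots,z^d;\ y,\ x_S\,y,\ y\,\bar x_S,\
\underbrace{y,\ldots,y}_{d-3}\big).
\end{equation}
By Lemma~\ref{lem_alt}, $f_\cS$ is an identity of $\Mat_d(\F)$.

\begin{theorem}\label{thm_remote}
  Suppose $d\geq 3$ and $\F$ has more than $d$ elements. Then
  $\cost_d(f_\cS)\geq|\cS|$ for every family $\cS$.
\end{theorem}
\begin{proof}
  Choose distinct $\lambda_0,\ldots,\lambda_d\in\F$, and let $E_{ij}$
  denote the matrix units. Let $\alpha$ and $\beta$ range over the
  subsets of $[n]$, and write $\alpha_i,\beta_i\in\{0,1\}$ for their
  indicators. Define
  \[
  \rho_{\alpha,\beta}(z)=\sum_{j=0}^{d}\lambda_jE_{jj},\qquad
  \rho_{\alpha,\beta}(y)=\sum_{j=0}^{d-1}E_{j,j+1},\qquad
  \rho_{\alpha,\beta}(x_i)=\alpha_iE_{11}+\beta_iE_{33},
  \]
  and send any other variable to $0$. This is a split family.

  Each term of Equation~(\ref{eq_f}) is a signed monomial
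  \[
  z^{\sigma(0)}\,y\,z^{\sigma(1)}\,x_S\,y\,z^{\sigma(2)}\,y\,
  \bar x_S\,z^{\sigma(3)}\cdots z^{\sigma(d)}
  \]
  with exactly $d$ occurrences of $y$. Each $y$ advances the state by
  one, and all other factors are diagonal. So $z^{\sigma(j)}$ is read
  in state $j$, $x_S$ in state $1$, and $\bar x_S$ in state $3$. The
  $[0,d]$ entry of the monomial is therefore
  \[
  \prod_{j=0}^{d}\lambda_j^{\sigma(j)}\cdot
  \prod_{i\in S}\alpha_i\cdot\prod_{i\in S}\beta_i .
  \]
  Summing with signs over $\sigma$, and then over $S$, gives
  \[
  M(f_\cS)=\Delta\cdot ZZ^{\mathrm T}.
  \]
  Here $\Delta=\prod_{i<j}(\lambda_j-\lambda_i)\neq 0$, and $Z$ is the
  $2^n\times|\cS|$ matrix with $Z(\alpha,S)=1$ if $S\subseteq\alpha$
  and $Z(\alpha,S)=0$ otherwise. The rows of $Z$ indexed by $\cS$ form
  a unitriangular matrix when the sets are ordered by size. Hence $Z$
  is injective, $Z^{\mathrm T}$ is surjective, and $ZZ^{\mathrm T}$ has
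  rank $|\cS|$. Now apply Theorem~\ref{thm_rank}.
\end{proof}

\section{Lower bounds for Proofs of Matrix Identities}
\label{sec_lb}

Throughout this section $d\geq 3$ is fixed, $\F$ has more than $d$
elements, and $\cB$ is any finite set of identities of $\Mat_d(\F)$.
Implied constants may depend on $d$ and $\cB$.

It remains to find large families $\cS$ for which $f_\cS$ has small
circuits. Introduce variables $t_0,\ldots,t_d$, and fix a formula for
the polynomial
\begin{equation}\label{eq_W}
W(z,y,t_0,\ldots,t_d)=\sum_\sigma\sgn(\sigma)\,
z^{\sigma(0)}\,y\,z^{\sigma(1)}\,t_{\sigma(2)}\,z^{\sigma(3)}
\prod_{j=4}^{d}\big(y\,z^{\sigma(j)}\big),
\end{equation}
where the product is taken in increasing order of $j$. This formula
does not depend on $n$. Comparing with Equation~(\ref{eq_f}), we have
\begin{equation}\label{eq_T}
f_\cS=W(z,y,T_0,\ldots,T_d),\qquad\mbox{where}\quad
T_j=\sum_{S\in\cS}x_S\,(y\,z^j\,y)\,\bar x_S.
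\end{equation}
The $T_j$ are variants of the palindrome polynomial, which Nisan
\cite{N} used to separate noncommutative circuits from ABPs.

\subsection{The linear degree case}

\begin{theorem}\label{thm_exp}
  There are explicit noncommutative circuits $F_n$ of size $O(n)$, in
  $n+2$ variables, that compute identities of $\Mat_d(\F)$ of degree
  $2n+O(1)$, such that every $\PB{\cB}$-proof of $F_n=0$ has at least
  $2^n/c_\cB$ lines.
\end{theorem}
\begin{proof}
  Let $\cS$ consist of all subsets of $[n]$. For $0\leq j\leq d$, put
  \[
  T_j^{(0)}=y\,z^j\,y,\qquad
  T_j^{(i)}=T_j^{(i-1)}+x_i\,T_j^{(i-1)}\,x_i\quad(1\leq i\leq n).
  \]
  By induction, $T_j^{(i)}=\sum_{S\subseteq[i]}x_S(yz^jy)\bar x_S$. So
  $T_j=T_j^{(n)}$ has a circuit of size $O(n)$. Let $F_n$ be the
  formula for $W$ with each leaf $t_j$ replaced by a copy of this
  circuit. Then $F_n$ has size $O(n)$, and it computes $f_\cS$ by
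  Equation~(\ref{eq_T}). Its degree is $2n+d(d+3)/2$. The lower bound
  follows from Theorem~\ref{thm_remote} and Lemma~\ref{lem_lines}.
\end{proof}

\subsection{The constant degree case}

The hard identities of \cite{LT} have constant degree. With that
restriction we still obtain every polynomial bound.

\begin{theorem}\label{thm_const}
  For every constant $\ell$ there are explicit noncommutative circuits
  $F_{n,\ell}$ of size $O(\ell n)$ that compute identities of
  $\Mat_d(\F)$ of degree $2\ell+O(1)$, such that every $\PB{\cB}$-proof
  of $F_{n,\ell}=0$ has at least $\binom{n}{\ell}/c_\cB$ lines.
\end{theorem}
\begin{proof}
  Let $\cS$ consist of the subsets of $[n]$ of size $\ell$. Put
  $T_j^{(i,0)}=yz^jy$ for all $i$, and $T_j^{(0,k)}=0$ for $k\geq 1$.
  For $i,k\geq 1$ put
  \[
  T_j^{(i,k)}=T_j^{(i-1,k)}+x_i\,T_j^{(i-1,k-1)}\,x_i.
  \]
  Then $T_j=T_j^{(n,\ell)}$ has a circuit of size $O(\ell n)$. The rest
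  of the proof is as for Theorem~\ref{thm_exp}.
\end{proof}

\begin{remark}
  Only the $\cB$-axioms were counted. Both theorems therefore remain
  true if every equation valid in $\fx$ is allowed as an axiom. One may
  even allow all identities of $\Mat_d(\F)$ as axiom schemes, if each
  use is charged the ABP size of the scheme. When $\cB$ is a basis, the
  count of $\cB$-axioms is optimal up to a constant factor, because
  Equation~(\ref{eq_f}) writes $f_\cS$ as a sum of $|\cS|$ instances of
  one fixed identity.
\end{remark}

\begin{remark}
  Exponential lower bounds for noncommutative circuits have recently
  been proved; see Raz \cite{Ra} and the references there. We do not
  use them. Our identities have circuits of linear size, and our bounds
  hold even when the circuits inside the proof are arbitrarily large.
\end{remark}

\section{A strict hierarchy of proof systems}
\label{sec_hier}

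An identity of $\Mat_d(\F)$ has no constant term, so it is also an
identity of $\Mat_{d-1}(\F)$. We can therefore compare its proofs at
the two levels.

\begin{theorem}\label{thm_hier}
  Let $\F$ have characteristic zero and let $d\geq 3$. Let $\cB$ and
  $\cB'$ be finite bases of the identities of $\Mat_d(\F)$ and
  $\Mat_{d-1}(\F)$ respectively.
  \begin{enumerate}
  \item An equation that has a $\PB{\cB}$-proof with $q$ lines has a
    $\PB{\cB'}$-proof with $O(q)$ lines.
  \item The equation $F_n=0$ of Theorem~\ref{thm_exp} has a
    $\PB{\cB'}$-proof with $O(1)$ lines and total size $O(n)$, while
    its $\PB{\cB}$-proofs need $\Omega(2^n)$ lines.
  \end{enumerate}
\end{theorem}
\begin{proof}
  The axioms and rules are schemes. So if we replace every occurrence
  of a variable in a proof by a copy of a fixed circuit, we obtain a
  proof with the same number of lines.

  Each $P\in\cB$ is an identity of $\Mat_{d-1}(\F)$, so $P=0$ has a
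  $\PB{\cB'}$-proof. Fix one such proof for each $P$. By substituting
  into these proofs we can derive every $\cB$-axiom in $O(1)$ lines.
  This proves the first part.

  For the second part, we show that $W$ is an identity of
  $\Mat_{d-1}(\F)$. Group the terms of Equation~(\ref{eq_W}) by the
  value $j=\sigma(2)$. Up to a sign that depends only on $j$, the $j$th
  group is
  \[
  \Alt\big(p_0,\ldots,p_{d-1};\ y,\ t_j,\
  \underbrace{y,\ldots,y}_{d-3}\big),
  \]
  where $p_0,\ldots,p_{d-1}$ is the list $1,z,\ldots,z^d$ with $z^j$
  removed. By Lemma~\ref{lem_alt} with $e=d-1$, each group is an
  identity of $\Mat_{d-1}(\F)$.

  Hence $W=0$ has a $\PB{\cB'}$-proof, and this proof does not depend
  on $n$. Substituting the circuits for $T_0,\ldots,T_d$ in place of
  $t_0,\ldots,t_d$ gives a proof of $F_n=0$ with $O(1)$ lines, each of
  size $O(n)$. The lower bound is Theorem~\ref{thm_exp}.
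\end{proof}

\begin{remark}
  The argument of Section~\ref{sec_decomp} needs $d\geq 3$. It uses
  four states: one on which left multipliers act as constants, one for
  $\alpha$, one for the cut, and one for $\beta$. For $d=2$ in
  characteristic zero we have only the bound of
  Corollary~\ref{cor_pc}. That bound applies because
  Equation~(\ref{eq_assoc}) holds in $\fx$, and $\Pc$ derives every
  axiom of level $2$ in $O(1)$ lines. Superpolynomial lower bounds for
  levels $1$ and $2$ remain open. Our argument also says nothing about
  systems that have a substitution rule or Boolean axioms.
\end{remark}

\end{document}
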